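# Existence and uniqueness for Lagrangian mean curvature flow from conical and edge singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth Lagrangian mean curvature flows out of compact Lagrangians in Kähler–Einstein manifolds that are conically singular along a submanifold of any dimension. The cones need only be filled by Lagrangian expanders, and the flow is determined by these expanders. In particular, the flow performs Lagrangian surgery along clean intersections. For transverse double points in a Calabi–Yau manifold, we prove that the flow is unique among all flows that are locally embedded, exact and almost calibrated. No curvature bound or blow-up behaviour is assumed.

## 1. Introduction

### 1.1 Previous results

Joyce [Jo, Problem 3.14] asked for a proof that a transverse double point can be opened by a unique Lagrangian mean curvature flow modelled on a Joyce–Lee–Tsui (JLT) expander [JLT]. Begley and Moore [BM] proved existence in $\mathbb C^n$, for finitely many singular points, each asymptotic to a pair of planes carrying such an expander.

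The strongest result I know of is due to Ghosh [Gh]. He proves existence in Calabi–Yau manifolds for isolated singularities whose cones are unions of special Lagrangian cones, are approached at a polynomial rate, and are filled by expanders. His solution is locally unique in $C^2$. It is also unique among flows that extend to the parabolic blow-up as manifolds with a-corners. Both statements presuppose control of the competing flow near the singularity at all small times.

There are related results for hypersurfaces with isolated singularities [CDS, Ch] and for Ricci flow from edges [La].

### 1.2 Setting

Let $(M,g,J,\omega)$ be a complete Kähler–Einstein manifold of complex dimension $n$, with $\omega=g(J\cdot,\cdot)$. Let $S\subset M$ be a closed embedded isotropic submanifold of dimension $k\le n-1$, where $k$ may depend on the component. Then $\mathcal E=(TS\oplus JTS)^\perp$ is a Hermitian subbundle of the normal bundle $\nu S$, of rank $m=n-k$.

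Near $S$ we identify $M$ with $\nu S$ by the exponential map. Let $r$ equal the distance to $S$ near $S$, and be smooth and positive on $M\setminus S$.

Let $Z$ be a closed embedded submanifold of the unit sphere bundle of $\mathcal E$ that submerses onto $S$. Put $\mathcal C=\{\sigma z:\sigma>0,\ z\in Z\}$, and assume that each fibre $\mathcal C_y$ is Lagrangian in $\mathcal E_y$.

**Initial data.** Throughout, $L$ is a smooth Lagrangian, properly immersed in $M\setminus S$, with $L\cup S$ compact. Near $S$ it is a graph $\{x+u(x):x\in\mathcal C\}$, where $u(x)\in\nu_yS$ for $x\in\mathcal C_y$ and
$$|x|^{j-1}|\nabla^ju|\to0\quad\text{as }|x|\to0,\qquad j\ge0.\tag{1}$$
The case $k=0$ is that of isolated conical singularities.

**Expanders.** An *expander family* is a proper immersion $\Sigma\to\mathcal E$, submersing onto $S$, such that:

- each fibre $\Sigma_y$ is Lagrangian in $\mathcal E_y$ and satisfies $H=x^\perp/2$;
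- as $\sigma\to0$, $\sigma\Sigma\to\mathcal C$ smoothly, with multiplicity one, on compact subsets of $\mathcal E\setminus 0$.

**Flows.** A *flow from $L$* is a smooth mean curvature flow $G_t:N\to M$, $0<t\le T$, of a closed manifold, that stays in a compact set and attains $L$ in the following sense. As $t\to0$, $G_t\to L$ as Radon measures, and away from $S$ the flow extends smoothly to $t=0$ with initial value $L$. We identify flows that agree for small $t$ up to reparametrisation.

The flow is *modelled on $\Sigma$ along $s_i\to0$* if the following holds for every $\Lambda$. For large $i$, the part of $G_{s_i}$ in $\{r<2\Lambda\sqrt{s_i}\}$ is the normal graph of a field $W_i$ over a part of $\sqrt{s_i}\,\Sigma$ containing $\{r<\Lambda\sqrt{s_i}\}$, and
$$\sup\sum_{j\le3}s_i^{(j-1)/2}|\nabla^jW_i|\to0.$$
It is *modelled on $\Sigma$* if this holds along every sequence.

### 1.3 Results

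**Theorem A.** *For every expander family $\Sigma$ there is a Lagrangian flow $G^\Sigma$ from $L$ modelled on $\Sigma$. It satisfies $|A|\le C(t+r^2)^{-1/2}$, and it is embedded if $L$ and $\Sigma$ are. Every flow from $L$, Lagrangian or not, that is modelled on $\Sigma$ along a single sequence equals $G^\Sigma$.*

Compared with [BM, Gh], the singularities need not be isolated and the cones need not be minimal or zero-Maslov. No rate is required in (1), and $M$ need not be Calabi–Yau. For example, the theorem applies to the Schoen–Wolfson cone $\{\sigma(\sqrt2e^{3i\tau},i\sqrt3e^{-2i\tau})\}$, which is filled by an expanding Möbius band of Lee and Wang [LW].

Two transverse Lagrangian planes in $\mathbb C^m$ can be written in unitary coordinates as $P_1=\mathbb R^m$ and $P_2=\operatorname{diag}(e^{i\phi_j})\mathbb R^m$, with $\phi_j\in(0,\pi)$. They carry a JLT expander when
$$\phi_1+\dots+\phi_m<\pi.\tag{$*$}$$

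**Corollary B.** *Suppose that near $S$ a closed immersed Lagrangian consists of two embedded sheets $L_1,L_2$ meeting cleanly along $S$. Suppose that the planes $P_i=T_yL_i\cap\mathcal E_y$ satisfy $(*)$ for all $y\in S$. Then their JLT expanders form an expander family. Hence there is a unique flow modelled on them, and it is Lagrangian.*

The angles may vary along $S$, and $(*)$ is automatic if $\dim S=n-1$.

In the next two theorems $M$ is Calabi–Yau and $S$ is finite. A property holds *near $S$* if it holds in a fixed small ball about each point of $S$, for all small $t$. We call a Lagrangian flow:

- *exact* there if a primitive of $\omega$ on the ball pulls back to an exact form;
- *zero-Maslov* there if its Lagrangian angle $\theta$ has a real-valued lift;
- *almost calibrated* there if moreover $|\theta-\theta_0|\le\pi/2-\delta$ for constants $\theta_0$ and $\delta>0$.

**Theorem C.** *The map $\Sigma\mapsto G^\Sigma$ is a bijection from zero-Maslov expander families to the Lagrangian flows from $L$ that are exact and zero-Maslov near $S$ and satisfy $\sup\sqrt t\,|A|<\infty$.*

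So in this class the existence of an expander is necessary as well as sufficient. For the singularities treated by Begley and Moore, no curvature bound is needed.

**Theorem D.** *Let $n\ge2$, let each cone be a pair of planes satisfying $(*)$, and let $\Sigma$ consist of their JLT expanders. Then $G^\Sigma$ is the only Lagrangian flow from $L$ that is embedded, exact and almost calibrated near $S$.*

Embeddedness cannot be dropped, since a smooth immersion can also flow with its double points intact.

Theorem A rests on the fact that the linearised flow along a Lagrangian is the Hodge heat equation. This is the parabolic form of Oh's second variation formula; see [LN, Su] for weighted versions. Theorems C and D use a caloric function exploited in [N1, N2, BM]. Theorem D also uses a quantitative version of the Floer-theoretic argument of Imagi, Joyce and Oliveira dos Santos [IJO], which goes back to Thomas and Yau.

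**Notation.** Families of immersions are parametrised with normal velocity unless stated otherwise. We write $\Delta$ for the rough Laplacian and $\Delta_H=dd^*+d^*d$. Put $\rho=\sqrt{t+r^2}$. A *weight* is a function
$$w=w_{a,b}=t^a(\sqrt t/\rho)^b,\qquad a,b\ge0,\quad a+b>0.$$

## 2. A Liouville theorem

A *model flow* is $\mathbb R^k\times\sqrt t\,\Gamma\subset\mathbb C^k\times\mathbb C^m$, where $\Gamma$ is a component of some $\Sigma_y$. On it, $r$ is the distance to $\mathbb R^k\times0$.

**Lemma 1.** *Let $\eta$ be a smooth family of differential forms on a model flow, for $0<t\le1$. If $\partial_t\eta=-\Delta_H\eta$ and $|\eta|\le Cw_{a,b}$, then $\eta=0$.*

*Proof.* Write $\eta=\sum\eta_I\wedge dz^I$, where $z\in\mathbb R^k$. The equation decouples. Fix $I$, let $p$ be the degree of $\eta_I$, and let $\zeta$ be $t^{-p/2}$ times the pullback of $\eta_I$ to $\Gamma$ by $x\mapsto\sqrt t\,x$. Put $f=|x|^2/4$ and $X=\nabla f$. Then $|\zeta|\le Ct^a(1+f)^{-b/2}$ and
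$$t\partial_t\zeta=t\Delta_z\zeta+\mathcal D\zeta,\qquad \mathcal D=-\Delta_H+\mathcal L_X-\tfrac p2=-(dd_f^*+d_f^*d)-\tfrac p2.$$
Here $d_f^*=d^*-\iota_X$ is the adjoint of $d$ for the measure $e^f$.

The expander equation gives
$$\nabla^2f=\tfrac12g+\langle H,A\rangle,\qquad(\Delta+\nabla_X)f=f+\tfrac m2,\qquad|\nabla f|^2\le f.$$
By the Weitzenböck formula, $\mathcal D=\Delta+\nabla_X+\mathcal B$ with $|\mathcal B|\le C|A|^2\le C_1/(1+f)$. For compactly supported $\xi$ we have
$$\int_\Gamma\langle\mathcal D\xi,\xi\rangle e^f\le-\frac12\int_\Gamma|\xi|^2e^f.\tag{2}$$
This is immediate for $p\ge1$. For $p=0$ it follows from the positive supersolution $e^{-f}$, since $\mathcal De^{-f}=-(\Delta f)e^{-f}\le-\frac m2e^{-f}$.

*Step 1: Gaussian decay.* Let $\mathcal H=t\partial_t-t\Delta_z-\Delta-\nabla_X-C_1/f$. Kato's inequality gives $\mathcal H|\zeta|\le0$ where $\zeta\ne0$. Choose real numbers $\kappa<a$ and $\gamma<b/2$ with $\kappa+\gamma>0$, and set
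$$\psi_1=e^{-3f/4},\qquad\psi_2=t^\kappa f^{-\gamma}(1+|z|^2+2kt).$$
Then $\mathcal H\psi_1\ge(\frac3{16}f-C_1/f)\psi_1$ and $\mathcal H\psi_2=(\kappa+\gamma+O(1/f))\psi_2$. Both are positive on $\{f\ge f_0\}$ if $f_0$ is large.

Choose $C_2$ with $|\zeta|\le C_2\psi_1$ on $\{f\le f_0\}$. For $\epsilon>0$, consider $|\zeta|/(C_2\psi_1+\epsilon\psi_2)$ on $\{f\ge f_0\}$. It tends to zero as $t\to0$, $f\to\infty$ or $|z|\to\infty$. By the maximum principle it is at most $1$. Letting $\epsilon\to0$ gives $|\zeta|\le C_2e^{-3f/4}$.

*Step 2: energy.* For a cutoff function $\chi$ on $\Gamma$, put $e(z,t)=\int\chi^2|\zeta|^2e^f$. Integration by parts and (2), applied to $\chi\zeta$, give
$$t(\partial_t-\Delta_z)e\le-e+\epsilon_\chi,\qquad\epsilon_\chi=2C_2^2\int|\nabla\chi|^2e^{-f/2}.$$
Thus $(\partial_t-\Delta_z)(te)\le\epsilon_\chi$. Since $e$ is bounded, the maximum principle on $\mathbb R^k$ gives $e\le\epsilon_\chi$. Letting $\chi\to1$ gives $\zeta=0$. ∎

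## 3. Perturbing approximate flows

Let $F_t:N\to M$, $0<t\le T$, be a smooth family of immersions of a closed manifold into a compact set. Given $q_i\in N$ and $t_i\to0$, consider the rescaled families $t\mapsto F_{t_it}$ in $(M,g/t_i)$, based at $(q_i,1)$. Call $F$ *admissible* if a subsequence always converges smoothly, in the pointed sense and locally in $t\in(0,\infty)$, to one of the following:

- a model flow, with $r/\sqrt{t_i}$ converging to the function $r$ of the model;
- a static Lagrangian plane, with $r(F_{t_i}(q_i))/\sqrt{t_i}\to\infty$.

For admissible $F$, arguing by contradiction shows that $A$, $\partial_tF$ and all their derivatives are bounded after rescaling by $t^{-1/2}$. In the same sense, the error $E=\partial_tF-H$ and all its derivatives tend to zero as $t\to0$. The intrinsic cylinders $B_{\sqrt t}(q)\times[t/2,t]$ therefore have uniformly bounded geometry after rescaling, and a weight varies by a bounded factor on each.

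Fix $\alpha\in(0,1)$. Let $|V|_{j,\alpha}(q,t)$ be the parabolic Hölder norm of $V$ on this cylinder. Derivatives and Hölder quotients are measured with length unit $\sqrt t$ and time unit $t$. Cylinders are truncated at the initial time if there is one. Put
$$\|V\|_{j,\alpha;w}=\sup|V|_{j,\alpha}/w.$$
We use the same notation for the spatial norms of a field at a single time.

**Lemma 2.** *Let $F$ be admissible and let $w$ be a weight. Let $\mathcal P=\nabla_t-\Delta-\mathcal B$ act on normal fields or on $2$-forms, with $|\mathcal B|\le C/t$. Suppose that in each limit above $\mathcal P$ converges to $\partial_t+\Delta_H$, where normal fields on the limit are identified with $1$-forms by $J$. Then there are $T_0$ and $C$ such that*
$$\sup|V|/w\le C\sup t|\mathcal PV|/w$$
*for all $T\le T_0$ and all locally $C^{2,\alpha}$ fields $V$ on $N\times(0,T]$ for which the left side is finite.*

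*Proof.* Otherwise there are $T_i\to0$ and $V_i$ with $\sup|V_i|/w=1$ and $\sup t|\mathcal PV_i|/w\to0$. Choose $(q_i,t_i)$ where $|V_i|\ge w/2$. Divide $V_i$ by $w(q_i,t_i)$ and rescale about this point.

By interior $L^p$ estimates, a subsequence converges locally uniformly to a smooth solution of the Hodge heat equation for $0<t\le1$. It is nonzero at the base point. On a model flow it is bounded by $Cw$, which contradicts Lemma 1. On a plane it is bounded by $t^{a+b/2}$, which contradicts the maximum principle. ∎

**Proposition 3.** *Let $F$ be admissible and $w=w_{1/2,b}$. There are $T_0,\epsilon_0,C>0$ with the following property. Let $0<2s<T\le T_0$, let $V_0$ be a smooth normal field along $F_s$, and suppose that*
$$\epsilon:=\|V_0\|_{2,\alpha;w}+\|tE\|_{0,\alpha;w}\le\epsilon_0,$$
*the second norm being taken over $[s,T]$. Then the mean curvature flow starting at time $s$ from the graph of $V_0$ exists on $[s,T]$. Up to reparametrisation it is the graph over $F_t$ of a normal field $V$ with $\|V\|_{2,\alpha;w}\le C\epsilon$.*

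*Proof.* *The equation.* Let $G=\exp_FV$. Parallel transport $\partial_tG-H_G$ back to $F$, and project it to the normal space of $F$ along the transported tangent space of $G$. The result vanishes exactly when $G$ is a reparametrised mean curvature flow.

The projection fixes $E$ for every $V$. So, by the variation formula for $H$, the result equals $E+\mathcal PV+\mathcal Q(V)$, where
$$\mathcal PV=\nabla_tV-\Delta V-\langle V,A_{ij}\rangle A_{ij}-(\bar R(V,e_i)e_i)^\perp.$$
The remainder $\mathcal Q$ is a smooth function of $(V,\nabla V,\nabla^2V,\nabla_tV)$ that vanishes to second order at $0$, uniformly on the rescaled cylinders. As $w\le\sqrt t$, for $V,V'$ of small norm we have
$$\|t(\mathcal Q(V)-\mathcal Q(V'))\|_{0,\alpha;w}\le C(\|V\|_{2,\alpha;w}+\|V'\|_{2,\alpha;w})\|V-V'\|_{2,\alpha;w}.\tag{3}$$

*The limit operator.* On a Lagrangian flow in $\mathbb C^n$, the tensor $h_{ijl}=\langle A_{ij},Je_l\rangle$ is totally symmetric. The Gauss equation then reads $\mathrm{Ric}_{pq}=\langle H,A_{pq}\rangle-h_{ijp}h_{ijq}$. For a $1$-form $\xi$ we have $\nabla_t\xi_p=\partial_t\xi_p+\langle H,A_{pq}\rangle\xi_q$. Hence, for $V=J\xi^\sharp$, the field $\mathcal PV$ corresponds to
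$$\partial_t\xi-\Delta\xi+\mathrm{Ric}\,\xi=(\partial_t+\Delta_H)\xi.$$
So Lemma 2 applies.

*The linear problem.* Since $N$ is closed, the problem $\mathcal PV=Y$, $V(s)=V_0$ is uniquely solvable. We claim that
$$\|V\|_{2,\alpha;w}\le C(\|V_0\|_{2,\alpha;w}+\|tY\|_{0,\alpha;w}),\tag{4}$$
with $C$ independent of $s$ and $T$.

We have $|(\partial_t-\Delta)w|\le Cw/t$. Comparison with multiples of $(t/s)^\ell w$, for a fixed large $\ell$, therefore bounds $|V|/w$ on $[s,2s]$ by the right side of (4). Next apply Lemma 2 to $\chi(t/s)V$, where $\chi=0$ on $(0,3/2]$ and $\chi=1$ on $[2,\infty)$. This gives the same bound on $[s,T]$. Local Schauder estimates, in the interior and at the initial time, then give (4).

By (3) and (4), solving $\mathcal PV'=-E-\mathcal Q(V)$ with $V'(s)=V_0$ defines a contraction $V\mapsto V'$ of a ball of radius $C\epsilon$. Its fixed point is smooth by parabolic regularity. ∎

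## 4. Proof of Theorem A

### 4.1 An approximate flow

For $R$ large, $\Sigma$ is, outside a compact set, a graph $\{x+v(x)\}$ over $\mathcal C\cap\{|x|\ge R\}$, with $v(x)\in\mathcal E_y$ normal to $\mathcal C_y$. So the end of $\sqrt t\,\Sigma$ is the graph of $v_t(x)=\sqrt t\,v(x/\sqrt t)$.

On $\{1/2\le|x|\le2\}$, $v_t$ tends to zero with all spatial derivatives as $t\to0$. On each fibre it solves graphical mean curvature flow, which expresses $\partial_tv_t$ as a smooth function of the $2$-jet of $v_t$. Thus $v_t$ is smooth up to $t=0$ there. By homogeneity, $v_t(x)=|x|\psi(x/|x|,t/|x|^2)$, where $\psi$ is smooth on $Z\times[0,R^{-2}]$ and $\psi(\cdot,0)=0$. Hence, for $R\sqrt t\le|x|\le1$,
$$|\nabla^jv_t|\le C_jt|x|^{-1-j},\qquad|\partial_t^l\nabla^jv_t|\le C_{jl}|x|^{1-j-2l}.\tag{5}$$

Fix a small $r_0$ and a cutoff $\chi$ with $\chi=1$ on $[0,2]$ and $\chi=0$ on $[3,\infty)$. For small $t$, define $F_t$ by replacing the end of $\sqrt t\,\Sigma$ with
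$$x+\chi\Big(\frac{|x|}{r_0}\Big)v_t(x)+\Big(1-\chi\Big(\frac{|x|}{R\sqrt t}\Big)\Big)u(x),\qquad x\in\mathcal C,\quad R\sqrt t\le|x|\le4r_0,$$
and continuing by $L$. This is a smooth family of closed immersed submanifolds, which we parametrise normally.

We check that $F$ is admissible. Suppose first that $r/\sqrt{t_i}$ stays bounded at the base points, which we may assume converge to some $y\in S$. By (1) the term containing $u$ disappears in the limit. The limit is therefore a component of $T_yS\times\sqrt t\,\Sigma_y$, a model flow.

For $|x|\ge3R\sqrt t$, $F_t$ is the Lagrangian $L$ displaced by $\chi v_t$. By (1) and (5), in this region
$$|\nabla_t^l\nabla^jA|+|\nabla_t^l\nabla^j\partial_tF|\le C_{jl}r^{-1-j-2l},\qquad|F_t^*\omega|\le Ct/r^2.$$
So if $r/\sqrt{t_i}\to\infty$, the limit is a static Lagrangian plane. This proves admissibility, together with the global bounds
$$|E|_{0,\alpha}\le C/\rho,\qquad|F_t^*\omega|\le C\sqrt t/\rho.\tag{6}$$
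Finally, $F_t\cap\{r\le\sigma\}$ has volume at most $C\sigma^m$ for $\sigma\ge\sqrt t$. Hence $F_t\to L$ as measures.

### 4.2 Existence

Take $w=w_{1/2,1/2}$, and let $\epsilon(T)$ be $\|tE\|_{0,\alpha;w}$ taken over $(0,T]$. We have
$$t|E|_{0,\alpha}/w=(\sqrt t\,|E|_{0,\alpha})^{1/2}(\rho|E|_{0,\alpha})^{1/2}.$$
So admissibility and (6) give $\epsilon(T)\to0$ as $T\to0$.

Apply Proposition 3 with $V_0=0$, and let $s\to0$ along a subsequence. The estimate of the proposition also holds on every shorter interval. We obtain a mean curvature flow $G=\exp_FV$ on $(0,T]$ with
$$|V|_{2,\alpha}\le C\epsilon(t)\,w.\tag{7}$$
By interior estimates and interpolation, $t^{-1/2}|V|_{j,\alpha}\to0$ uniformly for every $j$. Therefore $G$, parametrised normally, is admissible, is modelled on $\Sigma$, and converges to $L$ as measures.

It remains to check smoothness at $t=0$ away from $S$. Choose local coordinates in which a sheet of $L$ is a coordinate plane. The corresponding sheet of $G_t$ is the graph of a function $W$, with $|W|_{2,\alpha}\le Ct^{3/4}$ by (7). So $W$ and $DW$, extended by zero to $t=0$, are Hölder continuous. The flow equation has the form
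$$\partial_tW=g^{ij}(x,W,DW)\,\partial_{ij}W+b(x,W,DW).$$
Each component of $W$ thus solves a scalar parabolic equation with Hölder coefficients and zero initial values. Schauder theory and bootstrapping show that $W$ is smooth up to $t=0$. Hence $G^\Sigma:=G$ is a flow from $L$.

### 4.3 The flow is Lagrangian

Let $\eta=G_t^*\omega$. By admissibility, $\eta\to0$ uniformly as $t\to0$. By (6) and (7),
$$|\eta|\le Cw_{0,1/2}.\tag{8}$$
As in [Sm], $\eta$ satisfies a linear parabolic equation. We need its precise form.

Commuting derivatives gives $\bar\nabla_iH=\Delta G_i-\mathrm{Ric}_{il}G_l+\bar R(G_i,G_l)G_l$, where $G_i=dG(e_i)$. Since $\omega$ is parallel,
$$\partial_t\eta_{ij}=\Delta\eta_{ij}-\mathrm{Ric}_{il}\eta_{lj}-\mathrm{Ric}_{jl}\eta_{il}-2\omega(A_{li},A_{lj})+\mathcal K_{ij}.\tag{9}$$
By the Kähler symmetries and the Bianchi identity, $\mathcal K_{ij}=-\langle\bar R(G_i,G_j)G_l,JG_l\rangle$.

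The term $\mathcal K$ is a smooth function of the tangent plane. On a Lagrangian plane it is, up to sign, the restriction of the Ricci form, so it vanishes by the Einstein condition. The Lagrangian planes are the transverse zero set of $\Pi\mapsto\omega|_\Pi$ in the Grassmann bundle. By Hadamard's lemma, $\mathcal K=\mathcal B_0\eta$ with $\mathcal B_0$ bounded.

For small $t$, the map $J^\perp X=(JX)^\perp$ from tangent to normal vectors has a uniformly bounded inverse. If $X$ is tangent and $\nu'$ is normal, then $\omega(JX,\nu')=0$. Splitting $JX$ into tangent and normal parts gives $\omega(J^\perp X,\nu')=\eta(X,(J\nu')^\top)$. Consequently
$$-2\omega(A_{li},A_{lj})=-2\eta\big((J^\perp)^{-1}A_{li},(JA_{lj})^\top\big).$$
We regard the right side, antisymmetrised in $i,j$, as a linear operator applied to $\eta$. On a Lagrangian limit this operator becomes
$$\eta\mapsto2h_{lip}h_{ljq}\eta_{pq}=\big(\langle A_{ip},A_{jq}\rangle-\langle A_{iq},A_{jp}\rangle\big)\eta_{pq}.$$
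By the Gauss equation, this is the Riemann curvature term in the Weitzenböck formula for $-\Delta_H$ on $2$-forms.

The term $\mathcal B_0$ disappears under rescaling. So (9) reads $\mathcal P\eta=0$, for an operator $\mathcal P$ as in Lemma 2. That lemma and (8) give $\eta=0$, after decreasing $T$.

### 4.4 The outer region of an arbitrary flow

**Lemma 4.** *Let $G$ be any flow from $L$. There is $R$ such that, for small $t$, the part of $G_t$ in $\{r\ge R\sqrt t\}$ is the normal graph of a field $W$ over a part of $L$ containing $\{r\ge2R\sqrt t\}$, and*
$$|\nabla^jW|\le C_jtr^{-1-j},\qquad|\partial_t^l\nabla^jW|\le C_{jl}r^{1-j-2l}.$$

*Proof.* Outside a fixed neighbourhood of $S$ this follows from the definition.

Near $S$ we use pseudolocality [CY, Theorem 7.5], which provides $\epsilon>0$ with the following property. Suppose a smooth flow has no boundary in a small ball $B_\sigma(x)$, and that in this ball its initial slice is a graph through $x$ with $|A|\le1/\sigma$. Then $|A|\le1/(\epsilon\sigma)$ in $B_{\epsilon\sigma}(x)$ for $t\le\epsilon^2\sigma^2$.

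By (1) this applies at every $x\in L$ near $S$, with $\sigma=cr(x)$ for a fixed $c>0$. We also have $|\nabla^jA|\le C_jr^{-1-j}$ on $L$. The standard local derivative estimates propagate these bounds in $B_{\epsilon\sigma/2}(x)$ for $t\le\epsilon^2\sigma^2$.

By comparison with shrinking spheres, for $R$ large the balls $B_{\epsilon\sigma/4}(x)$ cover $G_t\cap\{r\ge R\sqrt t/2\}$ near $S$. Points of this region move with speed at most $C/r$. So each point with $r\ge R\sqrt t$ can be followed back, within the region, to a point of $L$. Integrating $\partial_tG=H$ and its derivatives from $t=0$ gives the graph and the estimates. ∎

For $G^\Sigma$, Lemma 4 and closeness to $\sqrt t\,\Sigma$ give the curvature bound and the embeddedness statement of Theorem A.

### 4.5 Uniqueness

Let $G'$ be a flow from $L$ modelled on $\Sigma$ along $s_i$. Fix a large $\Lambda$.

On $\{r\ge\Lambda\sqrt{s_i}\}$, both $G'_{s_i}$ and $G^\Sigma_{s_i}$ are graphs over $L$. By Lemma 4 their $C^3$ norms, after rescaling by $s_i^{-1/2}$, are at most $C/\Lambda$. On $\{r\le4\Lambda\sqrt{s_i}\}$, both are graphs over $\sqrt{s_i}\,\Sigma$, with rescaled norms tending to zero. On the overlap both are embedded single graphs over $\mathcal C$, so the two descriptions match.

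Since $\Lambda$ is arbitrary, $G'_{s_i}$ is the graph over $G^\Sigma_{s_i}$ of a normal field $V_i$ with $\|V_i\|_{2,\alpha;\sqrt t}\to0$.

Apply Proposition 3 with $F=G^\Sigma$, $E=0$, $w=\sqrt t$ and $s=s_i$. The time $T_0$ does not depend on $i$. For each fixed small $t$, it follows that $G'_t$ is a graph over $G^\Sigma_t$ of arbitrarily small $C^{2,\alpha}$ norm. Hence the two flows agree. ∎

## 5. Proof of Corollary B

We have $T_yL_i=T_yS\oplus P_i$. So $L_i$ is the graph over the bundle $P_i$ of a smooth function vanishing to second order on $S$, and (1) holds. We must show that the JLT expanders depend smoothly on $y$, even where some of the angles coincide.

For a positive definite symmetric $m\times m$ matrix $\mathsf a$, put
$$\Psi(\mathsf a,\tau)=\int_{-\infty}^\tau(\mathsf a^{-1}+\sigma^2)^{-1}\Big(\frac{e^{\sigma^2/2}\det(1+\sigma^2\mathsf a)-1}{\sigma^2}\Big)^{-1/2}d\sigma,\qquad\Phi(\mathsf a)=\Psi(\mathsf a,\infty),$$
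$$\Sigma(\mathsf a)=\{e^{i\Psi(\mathsf a,\tau)}(\mathsf a^{-1}+\tau^2)^{1/2}x:\ x\in S^{m-1},\ \tau\in\mathbb R\}.$$
For diagonal $\mathsf a$, [JLT, Theorems C and D] give the following.

- $\Sigma(\mathsf a)$ is an embedded Lagrangian with $H=x^\perp/2$, asymptotic to $\mathbb R^m\cup e^{i\Phi(\mathsf a)}\mathbb R^m$.
- Its Lagrangian angle lies between the values $\pi$ and $\operatorname{tr}\Phi(\mathsf a)$ taken at the two ends.
- $\Phi$ is a diffeomorphism onto the positive diagonal matrices of trace less than $\pi$.

For $m=1$, the last statement follows directly from the substitution $\sigma\mapsto\sigma/\sqrt{\mathsf a}$.

The formulas are smooth and $O(m)$-equivariant. They show that $\sigma\Sigma(\mathsf a)$ converges to its cone away from $0$, smoothly also in $\mathsf a$. By injectivity and permutation symmetry, $\mathsf a$ and $\Phi(\mathsf a)$ have the same eigenspaces. So $\Phi$ is a bijection onto the positive definite symmetric matrices of trace less than $\pi$.

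To see that $d\Phi$ is injective, write a symmetric matrix as $\mathsf b+[\xi,\mathsf a]$, with $\mathsf b$ commuting with $\mathsf a$ and $\xi$ skew. Its image is the orthogonal sum $d\Phi(\mathsf b)+[\xi,\Phi(\mathsf a)]$. If the first term vanishes, simultaneous diagonalisation gives $\mathsf b=0$. If the second vanishes, then $[\xi,\mathsf a]=0$. Thus $\Phi$ is a diffeomorphism.

Finally, $P_2=e^{i\Phi_y}P_1$ for a symmetric endomorphism $\Phi_y$ of $P_1$ with eigenvalues $\phi_j$. It is smooth in $y$, because $\cot\Phi_y$ represents $P_2$ as a graph over $JP_1$. Then $\Sigma_y=\Sigma(\Phi^{-1}(\Phi_y))$ is an expander family, and Theorem A applies. ∎

## 6. Proof of Theorem C

From now on $M$ is Calabi–Yau and $S$ is finite. We work in a small ball $B$ about $y\in S$, on which $g\le\nabla^2r^2\le3g$. Take Darboux coordinates that are unitary at $y$, and let $\lambda=\frac12\sum(x_j\,dy_j-y_j\,dx_j)$. Along a Lagrangian flow,
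$$H=J\nabla\theta,\qquad\partial_t\theta=\Delta\theta,\qquad\partial_t(G_t^*\lambda)=d(\lambda(H)-\theta).\tag{10}$$
In flat $\mathbb C^n$, a primitive $\beta$ of $\lambda$ on a Lagrangian satisfies
$$\nabla(\beta+t\theta)=J(x^\perp/2-tH).\tag{11}$$

Every flow from $L$ satisfies, for small $\sigma$,
$$\operatorname{vol}(G_t\cap\{r\le\sigma\})\le C\sigma^n\qquad(\sigma\ge\sqrt t).\tag{12}$$
Indeed, $(1-(r^2+3nt)/(8n\sigma^2))_+^3$ is a subsolution of the heat equation. Its integral over $G_t$ is therefore at most its initial integral over $L$.

**Lemma 5.** *Let $G$ be a Lagrangian flow from $L$ that is exact and zero-Maslov in $B$. Suppose that either $\sqrt t\,|A|$ is bounded, or $G$ is almost calibrated in $B$. Then there are primitives $\beta$ of $G_t^*\lambda$ such that $\varphi=\beta+t\theta$ satisfies*
$$(\partial_t-\Delta)\varphi=O(r),\qquad\varphi=o(r^2+t)\quad\text{as }(r,t)\to0.$$

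*Proof.* Call the part of $G_t$ in $\{r\le3R\sqrt t\}$ the *core*. By Lemma 4, after shrinking $B$, the rest of $G_t\cap B$ consists of collars that are graphs over $L$. For small $t$ every component contains a collar. Otherwise it would be closed and lie in the core, and so would disappear by time $Ct$.

Intrinsic balls of radius $\sigma\le\sqrt t$ centred near $y$ satisfy
$$\operatorname{vol}\ge c\sigma^n.\tag{13}$$
This is clear under the curvature bound. In the almost calibrated case we argue as in [N1]. Let $\Omega$ be the holomorphic volume form, and let $D$ be a domain in $G_t\cap B$. Stokes' theorem, applied to an isoperimetric filling of $\partial D$, gives
$$\operatorname{vol}D\le C\int_D\operatorname{Re}(e^{-i\theta_0}\Omega)\le C(\operatorname{vol}\partial D)^{n/(n-1)},$$
and this implies (13). (For $n=1$, (13) is trivial.)

By (12) and (13), any two points in one component of the core are joined in $G_t$ by a path of length at most $C\sqrt t$.

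The angle $\theta$ is bounded. In the almost calibrated case this is assumed. In the other case it is bounded on the collars by (1) and Lemma 4, and then on the core because $|\nabla\theta|\le C/\sqrt t$.

By (10) we can choose $\beta$ with $\partial_t\beta=\lambda(H)-\theta$. It extends smoothly to $t=0$ on $L\cap B$. Since $\lambda$ vanishes on $\mathcal C$, (1) gives $\beta|_{t=0}=c_j+o(r^2)$ on the $j$-th component of $L\cap B$, for constants $c_j$. By Lemma 4, $\partial_t\beta$ is bounded on $\{r\ge R\sqrt t\}$. So $\beta=c_j+O(t)$ where the $j$-th collar meets the core.

As $|\nabla\beta|\le Cr$, the oscillation of $\beta$ on each component of the core is $O(t)$. Letting $t\to0$ shows that the $c_j$ belonging to one component are equal. We may take them to be zero. Then
$$|\varphi|\le Ct+o(r^2).$$

We have $\Delta\beta=\lambda(H)+\operatorname{tr}_{TG}\bar\nabla\lambda$, and $\bar\nabla\lambda$ is skew at $y$. Hence $(\partial_t-\Delta)\varphi=O(r)$. Also $(\partial_t-\Delta)(r^2+4nt)\ge n$.

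Given $\epsilon>0$, choose $r_\epsilon$ so that on $\{r\le r_\epsilon\}$ we have $|(\partial_t-\Delta)\varphi|\le\epsilon$ and $|\varphi|\le Ct+\epsilon r^2/2$. Choose $t_\epsilon$ with $Ct_\epsilon\le\epsilon r_\epsilon^2/2$. The maximum principle on $\{r\le r_\epsilon,\ s\le t\le t_\epsilon\}$ gives
$$|\varphi|\le\epsilon(r^2+4nt)+Cs.$$
Now let $s\to0$. ∎

*Proof of Theorem C.* Let $\Sigma$ be zero-Maslov. Then $G^\Sigma_t\cap B$ retracts to its core, which is $C^1$-close to $\sqrt t\,\Sigma$, so it is zero-Maslov too. By (10) the periods of $\lambda$ are constant in time. They are $O(t)$, so they vanish. Thus the map is well defined. It is injective because $t^{-1/2}G_t^\Sigma\to\Sigma$.

Conversely, let $G$ be a flow in the stated class, and let $s_i\to0$. The immersions $s_i^{-1/2}G_{s_i}$ have locally bounded volume by (12). Their curvature is bounded, with all derivatives, by interior estimates. By the compactness theorem for such immersions [Br], a subsequence converges, in the sense of normal graphs, to a proper immersion $\Sigma_y$.

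This limit is Lagrangian and zero-Maslov. It is asymptotic to $\mathcal C_y$ by Lemma 4. By Lemma 5 it has $\beta+\theta=0$, so it is an expander by (11). Passing to one subsequence for all $y\in S$, we find that $G$ is modelled on $\Sigma$ along it. Theorem A gives $G=G^\Sigma$. ∎

## 7. Proof of Theorem D

Without a curvature bound, blow-up limits could be singular, so the uniqueness theorem of [IJO] for smooth expanders does not apply to them. We therefore use Floer theory before passing to the limit.

### 7.1 A Floer-theoretic estimate

Let $n\ge3$, and let $P_1,P_2\subset\mathbb C^n$ satisfy $(*)$. An *$\epsilon$-neck* is a connected, properly embedded, exact, zero-Maslov Lagrangian $K\subset\mathbb C^n$ such that:

- $K=P_1\cup P_2$ outside a compact set;
- the values $\theta_1,\theta_2$ of $\theta$ on the two ends satisfy $|\theta_1-\theta_2|<\pi$;
- $|\beta+\theta|\le\epsilon$ for some primitive $\beta$ of $\lambda|_K$.

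**Lemma 6.** *Let $K,K'$ be $\epsilon$-necks, and let $D$ be an open ball centred on $K'$ and disjoint from $K$. Then $\epsilon\ge c_0$, where $c_0>0$ depends only on $D$ and $K'\cap D$.*

*Proof.* As in [IJO, §2.4], embed $\mathbb C^n$ in the plumbing $T^*S^n\#T^*S^n$, whose core spheres are $Q_i=P_i\cup\{\infty_i\}$. Take all structures to be standard on a large ball. Then $K$ and $K'$ close up to compact exact graded Lagrangians, for which we keep the same names.

We use Floer cohomology over $\mathbb Z/2$. A transverse intersection point of $K_1$ and $K_2$, with angles $\phi_j'\in(0,\pi)$ from $TK_1$ to $TK_2$, has degree
$$\Big(\sum\phi_j'+\theta_{K_1}-\theta_{K_2}\Big)/\pi.\tag{14}$$

*Step 1: $K$ and $K'$ are isomorphic up to shift.* This step follows [IJO]. Grade the spheres so that $HF(Q_1,Q_2)$ lies in degree $1$. By [AS, Theorem 1.1 and §2.1], $K$ is quasi-isomorphic to a twisted complex on $V_1\otimes Q_1\oplus V_2\otimes Q_2$ in which no arrow is an identity morphism.

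The other morphisms between the $Q_i$ have positive degree. For degree reasons they act trivially on Floer cohomology with the cotangent fibre at $\infty_i$, which is therefore $V_i$. Since $K$ meets this fibre once, transversely, $V_i$ has rank one. So $K$ is built from one copy of each sphere, graded like the corresponding end of $K$.

As $HF^0(K,K)$ has rank one, the two copies are joined by a nonzero arrow of degree one. Hence $(\sum\phi_j+\theta_1-\theta_2)/\pi$ equals $1$ or $n-1$. By our hypotheses it is less than $2$, so it equals $1$. This determines the twisted complex up to shift.

The same holds for $K'$. After adding a multiple of $\pi$ to $\theta_K$ and subtracting it from $\beta_K$, we have $K\cong K'$.

*Step 2: actions.* Give a point of $K_1\cap K_2$ the action $\beta_{K_1}-\beta_{K_2}$. To check signs, let $K_1=\mathbb R^n$ and let $K_2$ be the graph of $J\nabla h$. Then the action is $h$ and the degree is the Morse index of $h$. So the differential raises action, and the output of a product has action at least the sum of the actions of the inputs.

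For connected $K_1\cong K_2$ we have $HF^0(K_1,K_2)=\mathbb Z/2$. Let $c(K_1,K_2)$ be the largest $c$ such that the generator is represented by a cocycle supported in action at least $c$. This spectral number has the following standard properties (see [Le] for spectral numbers and [Se] for products).

1. It is continuous under Hamiltonian deformations, and so is defined without transversality.
2. $c(K_1,K_3)\ge c(K_1,K_2)+c(K_2,K_3)$, since the product of the generators is the generator.
3. If $K_2$ is the graph over $K_1$ of a $C^2$-small function $h$ as above, then $c(K_1,K_2)=\min h$. Indeed, the Floer complex is then the Morse complex, whose unit is the sum of the local minima.

By (14) and approximation, $c(K_1,K_2)$ is the action of an intersection point at which $\theta_{K_1}\le\theta_{K_2}$. Therefore
$$c(K_1,K_2)\ge\min_{K_1\cap K_2}\big[(\beta+\theta)_{K_1}-(\beta+\theta)_{K_2}\big].\tag{15}$$

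Choose a bump function $h\le0$, compactly supported in $K'\cap D$, whose only critical values are $0$ and $\min h<0$. Take it so small that the graphs $K'_s$ of $sh$, $0\le s\le1$, differ from $K'$ only inside a Weinstein chart contained in $D$. This choice depends only on $D$ and $K'\cap D$.

The number $c(K',K'_s)$ is continuous in $s$ and lies in $\{0,s\min h\}$. It equals $s\min h$ for small $s$, so $c(K',K'_1)=\min h$.

The Lagrangian $K$ meets $K'$ and $K'_1$ only outside $D$, where they agree and have the same $\beta$ and $\theta$. On the two caps of the spheres, the bracket in (15) is constant. Hence (15) gives $c(K',K)\ge-2\epsilon$ and $c(K,K'_1)\ge-2\epsilon$. By property 2, $\min h\ge-4\epsilon$. ∎

### 7.2 The blow-up limit

The flow $G^\Sigma$ is embedded and exact near $S$, as shown above. It is almost calibrated near $S$ by Lemma 4, because the angle of $\Sigma$ lies in $[\sum\phi_j,\pi]$.

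Let $G$ be any flow with these three properties. Then $G_t\cap B$ is connected. Otherwise its two boundary spheres, which have linking number $\pm1$ in $\partial B$, would bound disjoint submanifolds of $B$.

Let $s_i\to0$, and put $G^i_t=s_i^{-1/2}G_{s_it}$ in the Darboux coordinates. By (12), a subsequence converges to an integral Brakke flow $\mu_t$ in $\mathbb C^n$ with initial value $P_1+P_2$. By Lemma 4, on $\{|x|>2R\sqrt t\}$ the convergence is smooth, and the limit is a multiplicity-one graph over the planes.

By Lemma 5, the rescaled functions $\varphi^i$ and $(\partial_t-\Delta)\varphi^i$ tend to zero locally uniformly. For a spatial cutoff $\chi$,
$$\frac d{dt}\int\chi^2(\varphi^i)^2\le-\int\chi^2|\nabla\varphi^i|^2+C\int_{\operatorname{spt}\chi}\Big((\varphi^i)^2+|\varphi^i|\,|(\partial_t-\Delta)\varphi^i|\Big).$$
So $\nabla\varphi^i\to0$ locally in space-time $L^2$. By (11) and Allard's compactness theorem, for almost every $t$ the measure $\mu_t$ is an integral varifold with
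$$H=x^\perp/(2t).\tag{16}$$

We will show that $G^i_t\to\sqrt t\,\Sigma$ smoothly. Theorem A then gives $G=G^\Sigma$. We use White's theorem [W1]: smooth flows converge smoothly near any point where the limit has Gaussian density one.

### 7.3 The case $n\ge3$

We claim that $\operatorname{dist}(q,t^{-1/2}G_t)\to0$ as $t\to0$, for every $q\in\Sigma$. If not, there are a ball $D$ about $q$ and a sequence as above with $G^i_1\cap D=\emptyset$.

The graph function $W$ of the limit satisfies $W=\partial_tW=0$ at $t=0$, because planes are minimal. Lemma 4 and Taylor's theorem give $|\nabla^jW|\le C_j|x|^{-3-j}$ at $t=1$. Fix a large $\Lambda$. For large $i$, each sheet of $G^i_1$ over $\{\Lambda\le|x|\le2\Lambda\}$ is then the graph of $J\nabla u$, with
$$|u|+\Lambda|\nabla u|+\Lambda^2|\nabla^2u|\le C\Lambda^{-2}.$$

On such a graph, $\beta=\frac12x\cdot\nabla u-u$ and $\theta=O(|\nabla^2u|)$, up to additive constants. Cut off $u$ in this annulus and continue by the planes. Since $\varphi^i\to0$, the result is a $C\Lambda^{-2}$-neck $K$ disjoint from $D$, once $i$ is large. The condition on the angles of its ends holds because $G$ is almost calibrated.

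By (5), the same construction turns $\Sigma$ into a $C\Lambda^{-2}$-neck $K'$ with $K'\cap D=\Sigma\cap D$. For large $\Lambda$ this contradicts Lemma 6, which proves the claim.

By the claim and (13), $\operatorname{spt}\mu_t\supset\sqrt t\,\Sigma$. Let $t$ be a time at which (16) holds. Then $\mu_t$ has density at least one at every point of its support. So
$$\mu_t'=\mu_t-\mathcal H^n\llcorner\sqrt t\,\Sigma$$
is an integral varifold, and it also satisfies (16). It has compact support, because for large $|x|$ the single graph $\mu_t$ contains the graph $\sqrt t\,\Sigma$. Testing its first variation with the vector field $x$ gives
$$n\,\mu_t'(\mathbb C^n)=-\int\frac{|x^\perp|^2}{2t}\,d\mu'_t\le0.$$
So $\mu_t'=0$. The limit is therefore the smooth multiplicity-one flow $\sqrt t\,\Sigma$, and the convergence is smooth.

### 7.4 The case $n=2$

Here we use a density argument in the spirit of [N2, LN]. By Huisken's monotonicity formula, the Gaussian density of $\mu$ at any $(x,t_0)$ with $t_0>0$ is at most $2$. Equality forces $x=0$ and $\mu_t=P_1+P_2$ for $t<t_0$.

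Suppose that equality holds, and fix $t\in(0,t_0)$. The convergence is then smooth away from the origin, so the angles $\theta^i$ converge to constants $\theta_j$ on $P_j\setminus0$. These constants differ, because $\theta_2-\theta_1\equiv\phi_1+\phi_2\not\equiv0\pmod\pi$. By connectedness, $\theta^i=(\theta_1+\theta_2)/2$ at some point of the rescaled core.

Now $\theta^i=-\beta^i/t+o(1)$, and the $\beta^i$ are locally uniformly Lipschitz. So $\theta^i$ stays away from $\theta_1$ and $\theta_2$ on an intrinsic ball of fixed radius about that point. These balls must converge to the origin. By (13) this gives $\mu_t(\{0\})>0$, which is false.

Hence all densities are less than $2$. By (16), tangent flows of $\mu$ are stationary integral cones for negative times. They are cycles mod $2$, because this property passes to limits of smooth flows [W2]. The link of such a cone is a geodesic net whose vertices have even valence less than $4$. With total density less than $2$, it must be a single great circle.

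Thus all densities on the support equal one, and $G^i$ converges smoothly to an embedded flow. Its slice at $t=1$ is a smooth embedded zero-Maslov expander asymptotic to $P_1\cup P_2$. By Lotay and Neves [LN], the only such expander in $\mathbb C^2$ is $\Sigma$. This completes the proof of Theorem D. ∎

## References

- [AS] M. Abouzaid, I. Smith, *Exact Lagrangians in plumbings*, Geom. Funct. Anal. 22 (2012).
- [BM] T. Begley, K. Moore, *On short time existence of Lagrangian mean curvature flow*, Math. Ann. 367 (2017).
- [Br] P. Breuning, *Immersions with bounded second fundamental form*, J. Geom. Anal. 25 (2015).
- [CDS] O. Chodosh, J. M. Daniels-Holgate, F. Schulze, *Mean curvature flow from conical singularities*, Invent. Math. 238 (2024).
- [Ch] J. Chen, *Genus increase in closed mean curvature flows*, arXiv:2610.35000.
- [CY] B.-L. Chen, L. Yin, *Uniqueness and pseudolocality theorems of the mean curvature flow*, Comm. Anal. Geom. 15 (2007).
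- [Gh] S. Ghosh, *Short-time existence of Lagrangian mean curvature flow*, arXiv:2507.10341.
- [IJO] Y. Imagi, D. Joyce, J. Oliveira dos Santos, *Uniqueness results for special Lagrangians and Lagrangian mean curvature flow expanders in $\mathbb C^m$*, Duke Math. J. 165 (2016).
- [JLT] D. Joyce, Y.-I. Lee, M.-P. Tsui, *Self-similar solutions and translating solitons for Lagrangian mean curvature flow*, J. Differential Geom. 84 (2010).
- [Jo] D. Joyce, *Conjectures on Bridgeland stability for Fukaya categories of Calabi–Yau manifolds, special Lagrangians, and Lagrangian mean curvature flow*, EMS Surv. Math. Sci. 2 (2015).
- [La] L. Lavoyer, *Ricci flow from spaces with edge type conical singularities*, arXiv:2305.00344.
- [Le] R. Leclercq, *Spectral invariants in Lagrangian Floer theory*, J. Mod. Dyn. 2 (2008).
- [LN] J. Lotay, A. Neves, *Uniqueness of Lagrangian self-expanders*, Geom. Topol. 17 (2013).
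- [LW] Y.-I. Lee, M.-T. Wang, *Hamiltonian stationary shrinkers and expanders for Lagrangian mean curvature flows*, J. Differential Geom. 83 (2009).
- [N1] A. Neves, *Singularities of Lagrangian mean curvature flow: zero-Maslov class case*, Invent. Math. 168 (2007).
- [N2] A. Neves, *Finite time singularities for Lagrangian mean curvature flow*, Ann. of Math. 177 (2013).
- [Se] P. Seidel, *Fukaya categories and Picard–Lefschetz theory*, EMS, 2008.
- [Sm] K. Smoczyk, *A canonical way to deform a Lagrangian submanifold*, arXiv:dg-ga/9605005.
- [Su] W.-B. Su, *$f$-minimal Lagrangian submanifolds in Kähler manifolds with real holomorphy potentials*, arXiv:1901.00259.
- [W1] B. White, *A local regularity theorem for mean curvature flow*, Ann. of Math. 161 (2005).
- [W2] B. White, *Currents and flat chains associated to varifolds, with an application to mean curvature flow*, Duke Math. J. 148 (2009).
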